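# Intrinsic hypercontractivity of quantum field Hamiltonians via a Lyapunov condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially cut off $P(\phi)_2$ Hamiltonian is intrinsically hypercontractive, for every polynomial and every coupling. On a circle it is intrinsically ultracontractive, and we find the optimal rate. For $\phi^4_2$ and $\phi^4_3$, the logarithmic Sobolev inequality of the vacuum is uniform in both cutoffs exactly when the mass gap is.

## 1. Introduction

Let $H=-\frac12\frac{d^2}{dx^2}+|x|^n$ with $n>2$, with ground state $\Omega$ and ground state energy $E_0$, and let $d\nu=\Omega^2dx$. Davies and Simon [DS] showed that the Markov semigroup
$$P_t=\Omega^{-1}e^{-t(H-E_0)}\Omega$$
maps $L^2(\nu)$ into $L^\infty$, and called this property intrinsic ultracontractivity. Intrinsic hypercontractivity, a weaker property, had been obtained by Eckmann [Ec] and Rosen [Ro]. By Gross's theorem [Gr1] it amounts to the logarithmic Sobolev inequality
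$$\mathrm{Ent}_\nu(f^2)\le c\,\mathcal E(f),\qquad \mathcal E(f)=\langle f\Omega,(H-E_0)f\Omega\rangle .\tag{1.1}$$

These oscillators are the one-mode models of a quantum field. For the field itself, hypercontractivity with respect to the *free* vacuum is classical [SH, Si]. Whether it holds with respect to the *interacting* vacuum is a question from the same period. To our knowledge it has remained open, even with a space cutoff. We prove the following.

* For every $P(\phi)_2$ Hamiltonian with a bounded, compactly supported space cutoff, (1.1) holds (Corollary 2.8).
* On a circle of length $L\ge1$, with $\deg P=n$, one has for small $t$ (Corollaries 2.9 and 3.2)
$$\log\|P_t\|_{L^2(\nu)\to L^\infty}\asymp L\,t^{-(n+2)/(n-2)} .$$
* For $\phi^4_2$ and $\phi^4_3$, the constant in (1.1) is controlled by the mass gap, uniformly in the volume and the lattice spacing (Theorem 3.4). So (1.1) survives the removal of both cutoffs in the whole high temperature phase.

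The method for the first two results has a formal resemblance to that of Cattiaux, Guillin and Wu [CGW], see also [CGWW]. They integrate a Lyapunov condition against $f^2$ to control the far region by the energy. On the remaining region they import a Super Poincaré inequality from a reference measure. Here the natural Lyapunov function is $1/\Omega$, but Wick ordering makes its drift rate unbounded from below. We proceed in three steps:

1. keep the square that is discarded when the Lyapunov condition is integrated, and turn it into a transport cost;
2. deduce that a state of finite energy is a free field plus a classical field of controlled classical energy;
3. estimate the entropy and $-\log\Omega$ in terms of this classical field.

The closest earlier results are the following. Aida [Ai] estimated spectral gaps of hyperbounded Schrödinger semigroups. Gross [Gr2] proved, with dimension-free constants, that intrinsic hypercontractivity is stable under adding a potential $V$ when both $V$ and $-V$ have suitable exponential moments. For a Wick polynomial of degree at least four, $e^{\kappa V}$ is not integrable for any $\kappa>0$.

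Bauerschmidt and Dagallier [BD] proved a logarithmic Sobolev inequality for the *space-time* measures $\phi^4_2$ and $\phi^4_3$, with the Dirichlet form of stochastic quantization. A non-constant function of the sharp-time field has infinite energy for that form, so their inequality does not give (1.1). We adapt their scheme in Section 3.3.

## 2. Results and examples

### 2.1. A Lyapunov condition for the vacuum measure

Let $L\ge1$. We treat two geometries together:

* the line $\mathbb R$, with a measurable cutoff $0\le g\le1$ supported in $[0,L]$;
* the circle $\mathbb R/L\mathbb Z$, with $g=1$.

The bare mass is normalized to $1$. Set $\omega=(1-\partial_x^2)^{1/2}$, write $\|\cdot\|$ for the $L^2(dx)$ norm, and let $\|v\|_{H^1}=\|\omega v\|$. Let $\gamma$ be the centered Gaussian measure with covariance $(2\omega)^{-1}$, realized on a separable Hilbert space of distributions containing $H^1$. The free Hamiltonian $H_0$ is the operator on $L^2(\gamma)$ with form
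$$h_0(F)=\tfrac12\int\|\nabla F\|^2d\gamma .$$

Let $P$ be a real polynomial of even degree $n\ge4$, with leading coefficient $b>0$. Let $a_k$ be the convolution of the field $a$ with a smooth approximate identity, and put
$$V_k(a)=\int g\,{:}P(a_k){:}\,dx,$$
with Wick ordering relative to $\gamma$. Along a subsequence, which we fix, $V_k$ converges almost everywhere. We denote the limit by $V(a)$ wherever it exists.

We use the following classical facts ([SH], [GJ], [Si, Ch. V]).

* $V$ and $e^{-V}$ belong to $L^p(\gamma)$ for all $p<\infty$.
* $H=H_0+V$ is essentially self-adjoint on $D(H_0)\cap D(V)$ and bounded below.
* $E_0=\inf\operatorname{spec}H$ is a simple isolated eigenvalue. Its normalized eigenfunction $\Omega$ is almost everywhere positive and lies in every $L^p(\gamma)$, $p<\infty$.
* $e^{-tH}$ is given by the Feynman–Kac formula.

Let $\nu=\Omega^2\gamma$, let $m>0$ be the spectral gap, and define $P_t$ and $\mathcal E$ as in the introduction. For bounded Lipschitz cylindrical $f$ one has $\mathcal E(f)=\frac12\int\|\nabla f\|^2d\nu$. Until Section 3.3, $C$ denotes constants that depend only on $P$.

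We also need coordinates. Choose a real orthonormal basis $(e_i)$ of $L^2(dx)$ such that each $e_i$ lies in a spectral subspace $\{\omega_i\le\omega<2\omega_i\}$, where $\omega_i$ is a power of $2$. Then $a=\sum\xi_i(2\omega)^{-1/2}e_i$, with $\xi_i$ independent standard Gaussians under $\gamma$. For $v=\sum w_i(2\omega)^{-1/2}e_i$ we have
$$\|v\|_{H^1}^2\le\sum\omega_iw_i^2,\qquad \sum\frac{w_i^2}{\omega_i}\le4\|v\|^2,\qquad \tfrac12h_0(F)\le\sum\omega_i\int(\partial_iF)^2d\gamma\le h_0(F).\tag{2.1}$$

Let $\mathcal C$ be the space of $C_b^\infty$ functions of finitely many $\xi_i$. It is a form core for $H$. Indeed truncation, conditioning on finitely many coordinates, and mollification approximate any $F\in D(H_0)\cap D(V)$ for the form $h_0(F)+\int(1+|V|)F^2d\gamma$.

The generator $\mathcal L$ of $P_t$ and the function $W=1/\Omega$ satisfy $\mathcal LW=-(V-E_0)W$. For $F=f/W\in\mathcal C$, the integrated form of this Lyapunov identity is
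$$\mathcal E(f)=\int\frac{-\mathcal LW}{W}f^2d\nu+h_0(F)=\int(V-E_0)F^2d\gamma+h_0(F).\tag{2.2}$$
The quantity it will control is the classical energy
$$\mathcal A(v)=\|v\|_{H^1}^2+\int g|v|^ndx .$$

**Theorem 2.1.** *Let $f\in D(\mathcal E)$ with $\nu(f^2)=1$. In both geometries,*
$$\mathrm{Ent}_\nu(f^2)\le C\,\mathcal E(f)+CL .\tag{2.3}$$
*On the circle, for all $0<s\le1$,*
$$\mathrm{Ent}_\nu(f^2)\le s\,\mathcal E(f)+CL\,s^{-\theta},\qquad\theta=\frac{n+2}{n-2}.\tag{2.4}$$

**Remark 2.2.** We assume no smallness, symmetry or convexity of $P$, and the proof uses no correlation inequality.

**Remark 2.3.** Dropping $h_0(F)$ from (2.2) gives the basic lemma of [CGW], in the case $\psi(u)=u$. That inequality gives no confinement here, because $V$ is unbounded from below. The term $h_0(F)$ compensates for the negative part of $V$.

*Proof of Theorem 2.1.* By Fatou's lemma we may assume that $F=f\Omega\in\mathcal C$, say $F=F(\xi_1,\dots,\xi_N)$. Apply Lemma 2.5 below to $f$ and to the constant $1$, and glue the two couplings along their Gaussian marginal. We obtain random fields with $X\sim\gamma$, $X+v\sim F^2\gamma$ and $X+v_0\sim\nu$, such that
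$$h_0(F)+\mathbb E\mathcal A(v)+\mathbb E\mathcal A(v_0)\le C(\mathcal E(f)+L).\tag{2.5}$$
Now split
$$\mathrm{Ent}_\nu(f^2)=\mathrm{Ent}_\gamma(F^2)+2\,\mathbb E[-\log\Omega(X+v)],$$
and fix $0<\tau\le1$.

The first term involves only the reference measure. The HWI inequality [OV] states that, relative to a log-concave probability measure on a Euclidean space, the entropy is at most the Wasserstein distance $W_2$ times the square root of the Fisher information. We use it on $\mathbb R^N$ with the norm $(\sum w_i^2/\omega_i)^{1/2}$. By (2.1),
$$\mathrm{Ent}_\gamma(F^2)\le4\sqrt{h_0(F)\,\mathbb E\|v\|^2}\le2\tau h_0(F)+\frac2\tau\,\mathbb E\|v\|^2 .$$

For the second term, apply Lemma 2.6 with $\Phi=X+v_0$ and $w=v-v_0$. Together with (2.5), this gives
$$\mathrm{Ent}_\nu(f^2)\le C\tau(\mathcal E(f)+L)+\frac C\tau\,\mathbb E\big(\|v\|^2+\|v_0\|^2\big).\tag{2.6}$$
Taking $\tau=1$ proves (2.3).

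For all real $z$ we have $z^2/\tau\le\tau|z|^n+\tau^{-\theta}$. On the circle $g=1$, so by (2.5) the last term of (2.6) is at most $C\tau(\mathcal E(f)+L)+CL\tau^{-\theta}$. Taking $\tau$ to be a small multiple of $s$ proves (2.4). ∎

The two lemmas used above rest on a pathwise bound for $V$. Absorbing the mixed Wick terms into the classical energy is the device of Barashkov and Gubinelli [BG]. We give an elementary version that allows rough cutoffs.

**Lemma 2.4.** *There is a measurable $R\ge0$ with $\gamma(R)\le CL$ such that, for all $a$ and all $v\in H^1$ for which $V(a+v)$ is defined,*
$$\frac b2\int g|v|^n-\frac18\|v\|_{H^1}^2-R(a)\le V(a+v)\le C\mathcal A(v)+R(a).$$

*Proof.* We start from
$${:}P(a_k+v_k){:}=P(v_k)+\sum_{j=1}^n\frac1{j!}P^{(j)}(v_k)\,{:}a_k^j{:}\,.$$
Cut $[0,L]$ into at most $2L$ intervals $I$ of length in $[\frac12,1]$, and write $g(J)=\int_Jg$. Fix $k$, $j$, and $I$ with $g(I)>0$. Put $Y(J)=\int_Jg\,{:}a_k^j{:}$ and $\kappa=1/(2n^2)$.

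The covariance kernel of $\gamma$ has a logarithmic singularity and decays exponentially. Hence that of $a_k$ is bounded in each $L^p(dx)$, $p<\infty$, uniformly in $k$ and $L$. Hölder's inequality gives $\gamma(Y(J)^2)\le Cg(J)^{2-\kappa}$.

Let $\mathcal D_i$, $i\ge0$, be nested partitions of $I$ into $2^i$ intervals of $g$-mass $\ell_i=2^{-i}g(I)$, and set
$$\Theta=\sup_i\max_{J\in\mathcal D_i}\ell_i^{\kappa-1}|Y(J)| .$$
Moments are equivalent on a Wiener chaos, so $\gamma(\Theta^q)\le C_q\sum_i2^{i(1-q\kappa/2)}$. This sum converges for large $q$. Thus every moment of $\Theta$ is bounded uniformly in $k$ and $I$.

For smooth $\varphi$, let $\varphi_J$ be its $g$-average on $J$, and let $T_i=\sum_{J\in\mathcal D_i}\varphi_JY(J)$. Then $T_i\to\int_Ig\varphi\,{:}a_k^j{:}$, and
$$|T_i|\le\Theta\,\ell_i^{-\kappa}\int_Ig|\varphi|,\qquad|T_{i+1}-T_i|\le2\Theta\,\ell_{i+1}^{1-\kappa}\int_I|\varphi'| .$$
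So, for every $i$,
$$\Big|\int_Ig\varphi\,{:}a_k^j{:}\Big|\le C\Theta\Big(\ell_i^{-\kappa}\int_Ig|\varphi|+\ell_i^{1-\kappa}\int_I|\varphi'|\Big).\tag{2.7}$$

Take $\varphi=P^{(j)}(v_k)$ and put $A_I=1+\int_I(v_k^2+v_k'^2+g|v_k|^n)$. Hölder's inequality and $\sup_I|v_k|\le CA_I^{1/2}$ give
$$\int_Ig|\varphi|\le Cg(I)^{1/n}A_I^{1-1/n},\qquad\int_I|\varphi'|\le CA_I^{(n-1)/2}.$$
Choose $i$ with $A_I^n\le2^i<2A_I^n$. For any $\delta>0$, the right side of (2.7) is then at most
$$C\Theta A_I^{1-1/(2n)}\le\delta A_I+C_\delta\Theta^{2n}.$$
Also $|P(z)-bz^n|\le\delta z^n+C_\delta$. Summing over $j$ and $I$, with $\delta$ small enough, we get
$$\Big|V_k(a+v)-b\int gv_k^n\Big|\le\min\big(\tfrac18,\tfrac b2\big)\mathcal A(v_k)+R_k(a),\qquad\gamma(R_k)\le CL,$$
where $R_k\ge0$ does not depend on $v$. Since $v_k\to v$ in $H^1$, the lemma holds with $R=\liminf R_k$, by Fatou's lemma. ∎

The next lemma is the usable form of the Lyapunov condition.

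**Lemma 2.5.** *One has $|E_0|\le CL$. If $f\in D(\mathcal E)$ and $\nu(f^2)=1$, there is a random pair $(X,v)$ with $X\sim\gamma$, $X+v\sim f^2\nu$ and*
$$\mathbb E\mathcal A(v)\le C(\mathcal E(f)+L).$$
*If $F=f\Omega\in\mathcal C$ depends on $\xi_1,\dots,\xi_N$, then $v$ moves only these coordinates, and $h_0(F)\le C(\mathcal E(f)+L)$.*

*Proof.* First let $F\in\mathcal C$. For the standard Gaussian $\gamma_1$ on $\mathbb R$, the inequalities of Talagrand and Gross give $W_2^2(\rho\gamma_1,\gamma_1)\le\int\rho'^2/\rho\,d\gamma_1$. We tensorize this as in [GLWY].

Couple the coordinates one after another. At step $i$, couple $\gamma_1$ optimally with the conditional law of $\xi_i$ under $F^2\gamma$ given the previous coordinates. Let $\rho_i$ be the density of the first $i$ coordinates. The displacement $w_i$ satisfies
$$\mathbb Ew_i^2\le\int\frac{(\partial_i\rho_i)^2}{\rho_i}d\gamma\le4\int(\partial_iF)^2d\gamma,$$
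where the last step is Cauchy–Schwarz. By (2.1), $\mathbb E\|v\|_{H^1}^2\le4h_0(F)$.

Now (2.2) and Lemma 2.4 give
$$\mathcal E(f)+E_0=h_0(F)+\mathbb EV(X+v)\ge\frac12h_0(F)+\frac b2\,\mathbb E\int g|v|^n-CL .$$
Taking the infimum over $F$ shows that $E_0\ge-CL$. Also $E_0\le\gamma(V)=P(0)\int g\le CL$. All the claims follow for $F\in\mathcal C$.

In general, approximate $f\Omega$ in form norm by normalized elements of $\mathcal C$. The corresponding laws converge in total variation, so the couplings are tight. The cost $\mathcal A$, extended by $+\infty$ outside $H^1$, is lower semicontinuous. Any weak limit of the couplings therefore has the required properties. ∎

It remains to bound the density $\Omega^2$ from below. Comparing $-\log\Omega$ with the energy is Rosen's idea [Ro], and the use of Jensen's inequality in the Feynman–Kac formula is Carmona's [Ca]. We apply Jensen's inequality under the interacting process, after a shift of the kind used in [ATW].

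**Lemma 2.6.** *Let $\Phi\sim\nu$, and let $w$ be a random element of $H^1$ such that the law of $\Phi+w$ is absolutely continuous with respect to $\gamma$. Then, for $0<\tau\le1$,*
$$\mathbb E[-\log\Omega(\Phi+w)]\le\frac1\tau\,\mathbb E\|w\|^2+C\tau\big(\mathbb E\mathcal A(w)+L\big).$$

*Proof.* We may assume $\mathbb E\mathcal A(w)<\infty$. Under $\mathbb P_a$, let $Z$ solve $dZ=-\omega Z\,ds+dB$ with $Z_0=a$, where $B$ is a cylindrical Brownian motion on $L^2(dx)$. By the Feynman–Kac formula, for $\gamma$-almost every $a$,
$$\mathsf D=\exp\Big(\tau E_0-\int_0^\tau V(Z_s)ds\Big)\frac{\Omega(Z_\tau)}{\Omega(a)}$$
is a well defined, positive probability density for $\mathbb P_a$. Call such $a$ good, and put $\hat{\mathbb P}_a=\mathsf D\,\mathbb P_a$. Both $\Phi$ and $\Phi+w$ are almost surely good.

Fix $(a,w)$ with $a$ and $a+w$ good, and let $\eta_s=1-s/\tau$. The process $Z_s+\eta_sw$ starts at $a+w$ and ends at $Z_\tau$. It has the additional drift $q_s=-w/\tau+\eta_s\omega w$, and
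$$\int_0^\tau\|q_s\|^2ds\le\frac{\|w\|^2}\tau+\tau\|w\|_{H^1}^2 .\tag{2.8}$$
Let $\mathsf G=\exp(-\int_0^\tau\langle q,dB\rangle-\frac12\int_0^\tau\|q\|^2)$. The Cameron–Martin formula gives
$$\Omega(a+w)=\hat{\mathbb E}_a\Big[e^{\tau E_0-\int_0^\tau V(Z_s+\eta_sw)ds}\,\Omega(Z_\tau)\,\mathsf G/\mathsf D\Big].$$
By the entropy inequality,
$$\hat{\mathbb E}_a[-\log\mathsf G]\le\hat{\mathbb E}_a\log\mathsf D+\log\mathbb E_a\mathsf G^{-1}=\hat{\mathbb E}_a\log\mathsf D+\int_0^\tau\|q_s\|^2ds .$$
Jensen's inequality therefore yields
$$-\log\Omega(a+w)\le-\tau E_0+\hat{\mathbb E}_a\Big[\int_0^\tau V(Z_s+\eta_sw)ds-\log\Omega(Z_\tau)+2\log\mathsf D\Big]+\int_0^\tau\|q_s\|^2ds .$$

Average this over $(a,w)=(\Phi,w)$. Each $Z_s$ then has law $\nu$, and the three terms in the bracket are bounded as follows.

* For fixed $s$, Lemma 2.5 lets us write $Z_s=X'+v'$ on an enlarged space, with $X'\sim\gamma$ and $\mathbb E\mathcal A(v')\le CL$. Lemma 2.4 gives $\mathbb EV(Z_s+\eta_sw)\le C(\mathbb E\mathcal A(w)+L)$. It also gives $\nu(V)\ge-CL$.
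* We have $\mathbb E\log\Omega(Z_\tau)=\frac12\mathrm{Ent}_\gamma(\Omega^2)$, which is finite and nonnegative.
* By stationarity, $\mathbb E\log\mathsf D=\tau(E_0-\nu(V))\le C\tau L$.

These bounds also show that the positive parts of the terms involved are integrable, which justifies the use of Jensen's inequality. We conclude with (2.8) and $|E_0|\le CL$. ∎

### 2.2. Equivalence with ultracontractivity

Families of inequalities such as (2.4) are equivalent to bounds on the semigroup. We quote the result of Davies and Simon in the form given in [Da, Th. 2.2.3, Lemma 2.2.6, Th. 2.2.7].

**Proposition 2.7.** *Let $P_t$ be a symmetric Markov semigroup on $L^2(\nu)$ with Dirichlet form $\mathcal E$. Consider the inequality*
$$\mathrm{Ent}_\nu(f^2)\le2\varepsilon\,\mathcal E(f)+2\beta(\varepsilon)\qquad\text{whenever }\nu(f^2)=1.\tag{2.9}$$

1. *Suppose (2.9) holds on the range of a continuous function $\varepsilon(p)>0$, $p\ge2$, and let $t=\int_2^\infty\varepsilon(p)\,dp/p<\infty$. Then $\log\|P_t\|_{2\to\infty}\le\int_2^\infty2\beta(\varepsilon(p))\,p^{-2}dp$.*
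2. *If $P_t$ is ultracontractive, then (2.9) holds with $\beta(\varepsilon)=\log\|P_\varepsilon\|_{2\to\infty}$.*

### 2.3. Examples

#### 2.3.1. The Hamiltonian with a space cutoff

Rothaus' lemma [Rot] states that $\mathrm{Ent}_\nu(f^2)\le\mathrm{Ent}_\nu((f-\nu f)^2)+2\mathrm{Var}_\nu(f)$. Combining it with (2.3) and $\mathrm{Var}_\nu(f)\le\mathcal E(f)/m$ gives the following.

**Corollary 2.8.** *In both geometries $H$ is intrinsically hypercontractive. More precisely, (1.1) holds with $c\le C(1+L/m)$.*

On the line $H$ has essential spectrum, so $P_t$ is not compact and cannot be ultracontractive.

#### 2.3.2. The Hamiltonian on a circle

Apply Proposition 2.7(1) to (2.4), with $\varepsilon(p)=\frac t{2\theta}(2/p)^{1/(2\theta)}$. The resulting integral is a constant times $Lt^{-\theta}\int_2^\infty p^{-3/2}dp$.

**Corollary 2.9.** *On the circle $H$ is intrinsically ultracontractive, and for $0<t\le1$,*
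$$\|P_t\|_{L^2(\nu)\to L^\infty}\le\exp\big(CL\,t^{-(n+2)/(n-2)}\big).$$

## 3. Properties and applications

### 3.1. Concentration of the vacuum and optimality

In this subsection and the next we work on the circle. Let $\bar a=L^{-1}\int a\,dx$.

**Proposition 3.1.** *There is $\alpha>0$, depending only on $P$, such that $\int\exp(\alpha L|\bar a|^{1+n/2})\,d\nu\le e^{CL}$.*

*Proof.* Under $\gamma$ the variable $\bar a$ is Gaussian with variance $1/(2L)$. Moreover $|\bar v|^n\le\mathcal A(v)/L$. So Lemma 2.5 gives, for all $f\in D(\mathcal E)$,
$$\int|\bar a|^nf^2d\nu\le C_1\big(L^{-1}\mathcal E(f)+\nu(f^2)\big).$$
Take $f^2=\exp(\alpha L\min(|\bar a|,r)^{1+n/2})$. Since $\|\nabla\bar a\|^2=1/L$, we have $\mathcal E(f)\le\alpha^2n^2L\int|\bar a|^nf^2d\nu$.

Choose $\alpha$ with $C_1\alpha^2n^2=\frac12$. Then $\int|\bar a|^nf^2d\nu\le2C_1\nu(f^2)$, so at least half of the mass of $f^2\nu$ lies in $\{|\bar a|^n\le4C_1\}$. Hence $\nu(f^2)\le2e^{CL}$. Now let $r\to\infty$. ∎

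**Corollary 3.2.** *There are $c_0,t_0>0$, depending only on $P$, such that $\log\|P_t\|_{2\to\infty}\ge c_0Lt^{-\theta}$ for $t\le t_0$.*

*Proof.* For a constant $z\ge1$, let $f^2\nu$ be the translate of $\gamma$ by $z$. Then
$$\mathcal E(f)=\tfrac12Lz^2+LP(z)-E_0\le CLz^n .$$
Proposition 3.1 and the entropy inequality give $\mathrm{Ent}_\nu(f^2)\ge\alpha Lz^{1+n/2}-CL$. By Proposition 2.7(2),
$$2\log\|P_t\|_{2\to\infty}\ge L\big(\alpha z^{1+n/2}-C-Ctz^n\big).$$
Choose $z^{n/2-1}=\alpha/(2Ct)$. ∎

### 3.2. Uniform convergence and excited states

**Corollary 3.3.** *The semigroup $P_t$ has a bounded kernel $k_t$ with respect to $\nu$, and $|k_t-1|\le e^{CL-m(t-2)}$ for $t\ge2$. If $H\Psi=E\Psi$ and $\|\Psi\|_{L^2(\gamma)}=1$, then almost everywhere*
$$|\Psi|\le\Omega\,\inf_{0<t\le1}\exp\big(t(E-E_0)+CLt^{-\theta}\big).$$

*Proof.* For the first claim, write $P_t-\nu=P_1(P_{t-2}-\nu)P_1$ and use Corollary 2.9 and its dual. For the second, apply Corollary 2.9 to $\Psi/\Omega=e^{t(E-E_0)}P_t(\Psi/\Omega)$. ∎

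### 3.3. Removing the cutoffs for quartic interactions

The bound of Corollary 2.8 grows with $L$, and for a general polynomial we do not remove this dependence. For quartic interactions correlation inequalities allow us to do so, also in two space dimensions. We follow the plan of [BD]. The new point is that the auxiliary mass is concentrated on one time slice.

Let $d\in\{1,2\}$ and $\Lambda=(\epsilon\mathbb Z/L\mathbb Z)^d$, where $\epsilon\le1\le L$ and $L/\epsilon$ is even. Integrals over $\Lambda$ mean $\epsilon^d\sum$, and points of $\mathbb R\times\Lambda$ are written $z=(s,x)$. Let $G^{(M)}$ be the Green function of $M-\partial_s^2-\Delta^\epsilon$ on $\mathbb R\times\Lambda$. For $\lambda>0$ and $\mu\in\mathbb R$, consider on the Euclidean space $L^2(\Lambda)$ the Hamiltonian
$$H=-\frac12\Delta_a+\int_\Lambda\Big(\frac12|\nabla^\epsilon a|^2+\frac{\mu_\epsilon}2a^2+\frac\lambda4a^4\Big)dx,$$
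with the usual counterterms
$$\mu_\epsilon=1+\mu-3\lambda G^{(1)}(0)+6\lambda^2\int(G^{(1)})^3 .$$

Let $\nu$ be its vacuum measure, $m$ its gap, and $c$ the best constant in (1.1). Let $\phi(s,x)$ be the stationary process with semigroup $P_t$. Write $S(z-z')=\langle\phi(z)\phi(z')\rangle$, and let $\chi=\int S$ be the susceptibility. Boundedness of $\chi$ is the usual definition of the high temperature phase.

**Theorem 3.4.** *One has $\sqrt\chi\le1/m\le c/2$. Conversely, if $\chi\le\bar\chi$, then $c\le C(\lambda,\mu,\bar\chi)$, with a constant independent of $\epsilon$ and $L$.*

From now on $C$ may depend on $\lambda,\mu,\bar\chi$. For $r\ge0$ and $h\in L^2(\Lambda)$, let $\langle\cdot\rangle_{r,h}$ be the law of $\phi$ reweighted by
$$\exp\big(\langle h,\phi(0,\cdot)\rangle-\tfrac r2\|\phi(0,\cdot)\|^2\big).$$
Let $S_r$ and $U_r$ be its two-point and truncated four-point functions at $h=0$.

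We use the following inequalities. The first three hold for finite ferromagnetic $\phi^4$ systems with site-dependent quadratic terms, and the fourth for nearest neighbour systems on even tori. They pass to our setting by discretizing time, at fixed $\epsilon$ and $L$.

* *Griffiths* [Si]: $0\le S_r\le S$.
* *Ding–Song–Sun* ([DSS], in the form stated in [BD, §2]): $0\le\langle\phi(z);\phi(z')\rangle_{r,h}\le S_r(z,z')$ for every $h$.
* *Skeleton inequalities* [BFS1, BFS2]: with $Q=S\cdot(S^2*S^2)$,
$$0\le U_r(z,z,z,z')+6\lambda\int S_r(z,y)^3S_r(y,z')\,dy\le54\lambda^2\int Q(z-y)S_r(y,z')\,dy .$$
Here we have already used $S_r\le S$ on the right.
* *Infrared bound* [FSS]: $\hat S(k)\le1/\hat k^2$, where $\hat k^2\asymp|k|^2$ is the symbol of $-\partial_s^2-\Delta^\epsilon$.

Put $u_r(s)=\int_\Lambda S_r((s,0),(0,x))\,dx$.

**Lemma 3.5.** *If $\chi\le\bar\chi$, then $u_r(0)\le\sqrt{\bar\chi}$ for all $r$. For $r\ge1$,*
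$$u_r(0)\le\frac1r+C\,\frac{\log(2+r)}{r^{3/2}} .$$

*Proof. Step 1: a priori bounds.* We have $\hat S\le\min(\bar\chi,1/\hat k^2)$. Integrating over the time frequency gives $u_r(0)\le u_0(0)\le\sqrt{\bar\chi}$. The Hausdorff–Young and Young inequalities give
$$\|S\|_2+\|S\|_{8/3}\le C,\qquad\|Q\|_1\le\|S\|_2\|S\|_{8/3}^4\le C .$$
Since $\|G^{(M)}\|_2\to0$ uniformly as $M\to\infty$, we can fix $M=M(\lambda,\bar\chi)\ge1$ such that $G=G^{(M)}$ satisfies
$$18\lambda^2\|G\|_2^3\,\|S\|_2\le\tfrac12 .\tag{3.1}$$
The bound on $\hat S$ also gives
$$\hat S-\hat G\le C(1+|k|^2)^{-2}.\tag{3.2}$$
The right side is integrable, so $S(0)-G(0)\le C$. Finally $0\le G^{(1)}-G\le C$, so
$$\mu_\epsilon-M=\mu'-3\lambda G(0)+6\lambda^2\int G^3\qquad\text{with }|\mu'|\le C .$$

*Step 2: the Schwinger–Dyson equation.* The Green function of $M-\partial_s^2-\Delta^\epsilon+r\delta_0(s)$ is $G_r=G-\Gamma_r$, where
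$$\Gamma_r(z,z')=L^{-d}\sum_pe^{ip(x-x')}\,\frac{e^{-\omega_p(|s|+|s'|)}}{2\omega_p}\,\frac r{2\omega_p+r}$$
and $\omega_p^2$ is the symbol of $M-\Delta^\epsilon$. By the maximum principle, $0\le\Gamma_r\le G$. We use the standard estimate
$$G(z)\le C(\epsilon+|z|)^{-d/2}e^{-|z|/C}.\tag{3.3}$$
The formula for $\Gamma_r$ shows that
$$\Gamma_r(z,z')\le G(s,0)\le\frac C{|s|},\qquad\int_{\mathbb R}\Gamma_r(z,z)\,ds\le C\log(2+r),\qquad|\widehat{G_r(z,\cdot)}|\le2\hat G .\tag{3.4}$$

Define $\mathcal N\psi(z)=\int G(y)^3(\psi(z)-\psi(z-y))\,dy$. By (3.3), $\int G^3(|y|^{1/4}+|y|)\,dy\le C$. In particular the symbol of $\mathcal N$ lies between $0$ and $C|k|^{1/4}$.

Below, powers of kernels are pointwise and $\circ$ denotes composition. Gaussian integration by parts gives
$$S_r=G_r-G_r\circ K_r,\qquad K_r(z,z')=(\mu_\epsilon-M)S_r(z,z')+\lambda\langle\phi(z)^3\phi(z')\rangle_{r,0}.\tag{3.5}$$
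Put $\rho_r(z)=\mu'+3\lambda(S_r(z,z)-G(0))$. The skeleton inequalities then read
$$0\le K_r-\rho_rS_r-6\lambda^2\big(\mathcal N+G^3-S_r^3\big)\circ S_r\le54\lambda^3\,Q\circ S_r .\tag{3.6}$$

*Step 3: a lower bound on $S_r$.* Let $e=\sup(G_r-S_r)_+$, which is finite for fixed $\epsilon$. We claim that $e\le C$.

By Step 1, $\rho_r\le C$. Also $G^3-S_r^3\le3G^2(\Gamma_r+e)$. So (3.5) and (3.6) give
$$G_r-S_r\le G_r\circ\big(C\,\mathrm{Id}+54\lambda^3Q+6\lambda^2\mathcal N+18\lambda^2G^2\Gamma_r+18\lambda^2e\,G^2\big)\circ S_r .$$
We bound each term by Cauchy–Schwarz and Young, using $\|S_r(\cdot,z')\|_2\le\|S\|_2$.

* The first two terms are at most $C$.
* The third is at most $C\||k|^{1/4}\hat G\|_2\le C$, by (3.4).
* For the fourth, $G^2\Gamma_r\le C|s|^{-1/4}G^{11/4}$. By (3.3), both $\|G^{11/4}\|_1$ and $\sup_z\||s|^{-1/4}G(z-\cdot)\|_2$ are bounded. So this term is at most $C$.
* The last is at most $e/2$, by (3.1).

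Hence $e\le C+e/2$, which proves the claim. It follows that $\rho_r(z)\ge-C-3\lambda\Gamma_r(z,z)$.

At $r=0$ the claim gives $S(0)-G(0)\ge-C$. Combined with (3.2), this bounds $\hat S-\hat G$ in $L^1$. Thus $\|S-G\|_\infty\le C$, and therefore $G^3-S_r^3\ge G^3-S^3\ge-CS^2$.

*Step 4: conclusion.* Take $z=0$ in (3.5), and integrate $z'$ over the slice $s'=0$. With $\zeta(s)=e^{-\sqrt M|s|}$ this gives
$$(r+2\sqrt M)\,u_r(0)=1-\int_{\mathbb R}\zeta(s)\int_\Lambda K_r((s,0),(0,x))\,dx\,ds .$$
By (3.6) and Step 3, the inner integral is at least
$$6\lambda^2\,\mathcal Nu_r(s)-C\big(1+\Gamma_r((s,0),(s,0))\big)\sup u_r .$$
Moreover
$$\Big|\int\zeta\,\mathcal Nu_r\,ds\Big|=\Big|\int u_r\,\mathcal N\zeta\,ds\Big|\le\sup u_r\;\|\zeta'\|_1\int G^3|y|\,dy\le C\sup u_r .$$
The Cauchy–Schwarz and Griffiths inequalities give $u_r(s)^2\le u_r(0)u_0(0)$. Using (3.4), we arrive at
$$r\,u_r(0)\le1+C\log(2+r)\sqrt{u_r(0)} .$$
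For $r\ge1$ this first gives $u_r(0)\le C/r$. Inserting that bound on the right proves the lemma. ∎

*Proof of Theorem 3.4.* The inequality $1/m\le c/2$ is the linearization of (1.1). For $A=\int_\Lambda a\,dx$, the Poincaré inequality gives $\nu(A^2)\le L^d/(2m)$. Hence
$$\chi=L^{-d}\int_{\mathbb R}\nu(A\,P_{|s|}A)\,ds\le m^{-2}.$$

For the converse we use the heat flow map of Kim and Milman [KM], a transport version of the criterion of [BB]; see also [Sh]. Let $b_r(h)$ be the mean of $\phi(0,\cdot)$ under $\langle\cdot\rangle_{r,h}$. Its Jacobian in $h$ is the covariance of $\phi(0,\cdot)$. By the Ding–Song–Sun inequality and Schur's test, this Jacobian has norm at most $u_r(0)$.

Let $Y_r=ra+B_r$, where $a\sim\nu$ and $B$ is an independent Brownian motion in $L^2(\Lambda)$. The density $p_r$ of $Y_r$ satisfies
$$\partial_rp_r=\tfrac12\Delta p_r-\mathrm{div}(p_rb_r),\qquad\nabla\log p_r(y)=b_r(y)-y/r .$$
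So $p_r$ is transported by the flow of the vector field $\frac12(b_r(y)+y/r)$, whose Lipschitz constant is at most $\frac12(u_r(0)+1/r)$. For $0<\delta<1<T$, the law of $Y_T/T$ is therefore the image of the law of $Y_\delta/\sqrt\delta$ under a map with squared Lipschitz constant at most
$$\frac1T\exp\int_0^Tu_r(0)\,dr .$$
By Lemma 3.5 this is at most a constant $K=K(\lambda,\mu,\bar\chi)$.

Let $\delta\to0$ and $T\to\infty$. The two laws converge to the standard Gaussian measure and to $\nu$, respectively. By tightness and the Arzelà–Ascoli theorem, $\nu$ is a $\sqrt K$-Lipschitz image of the standard Gaussian measure. The Gaussian logarithmic Sobolev inequality gives $c\le4K$. ∎

**Remark 3.6.** By [Gr1], Theorem 3.4 gives
$$|\langle f_1(\phi(0,\cdot))\,f_2(\phi(t,\cdot))\rangle|\le\|f_1\|_{L^p(\nu)}\|f_2\|_{L^p(\nu)},\qquad p=1+e^{-2t/C}.$$
Consider any sequence of cutoffs along which $\chi$ stays bounded. The smeared sharp-time fields are tight, since their covariance is bounded by $\sqrt\chi$. For bounded continuous cylindrical $f_1,f_2$ the inequality passes to every limit in law. The resulting continuum and infinite volume theories are thus hypercontractive in their own vacuum.

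**Remark 3.7.** The hypothesis holds at weak coupling, by the continuity argument of [BFS2]. Take $\mu=0$ and $\lambda\le1$, and suppose $\chi\le2$. Integrating (3.5) and (3.6) at $r=0$ over $\mathbb R\times\Lambda$, and using Step 3, gives
$$1\ge\chi\Big(1+3\lambda\big(S(0)-G^{(1)}(0)\big)+6\lambda^2\int\big((G^{(1)})^3-S^3\big)\Big)\ge\chi(1-C\lambda),$$
with $C$ absolute. At fixed cutoffs $\chi$ is continuous in $\lambda$ and equals $1$ at $\lambda=0$. Hence $\chi\le3/2$ for all small $\lambda$, uniformly in $\epsilon$ and $L$.
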